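\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\swapnumbers

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\DeclareMathOperator{\Index}{Index}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The zero-in-the-spectrum conjecture\\ in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be the universal cover of a closed Riemannian manifold $M$ with
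fundamental group $G$. Must zero lie in the spectrum of the Laplacian on
the $L^2$ differential forms of $X$? Equivalently, must one of the
unreduced homology groups $H_k(M,\ell^2(G))$ be non-zero? Gromov
\cite{Gromov86,Gromov93} asked this for contractible manifolds with a
discrete cocompact group of isometries, and the assertion that the
answer is then yes is the \emph{zero-in-the-spectrum conjecture}. Lott
\cite{Lott} asked the question without contractibility. In that
generality Farber and Weinberger \cite{FW} found counterexamples, and
Higson, Roe and Schick \cite{HRS} determined which groups occur:

\begin{theorem}\label{hrs}
Let $G$ be finitely presented, with $H_k(G,\ell^2(G))=0$ for $k\le 2$.
Then $G$ is the fundamental group of a finite $3$-complex, and of a
closed manifold of any given dimension $n\ge6$, whose homology with
coefficients in $\ell^2(G)$ vanishes in every degree.
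\end{theorem}

These manifolds are not aspherical. In the positive direction, Lott
\cite{Lott} answered the question in dimensions up to three (granted
geometrization), and for closed $4$-manifolds with a complex structure
or a Thurston geometry. For aspherical manifolds it also follows from
the strong Novikov conjecture for $C^*_r(G)$; see
\cite[Chapter~12]{Lueck}, and \cite[Section~11]{KKL} for a recent list
of known cases. We shall use one such case, due to Yu \cite{Yu98}:

\begin{theorem}\label{yu}
Zero lies in the spectrum of the Laplacian on forms of every uniformly
contractible complete Riemannian manifold of finite asymptotic
dimension.
\end{theorem}

One should not expect to remove the hypothesis on the group by that
route, since a counterexample to the strong Novikov conjecture for
$C^*_r(G)$ has been announced \cite{OpenAI}. Our aim is to prove
Gromov's conjecture in dimension four, the first open dimension, with no
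hypothesis on the group. The same theorem answers Lott's question for
universal covers of closed $4$-manifolds.

\begin{theorem}\label{main1}
Let $X$ be a simply connected Riemannian $4$-manifold on which a
discrete group acts properly and cocompactly by isometries. Then zero
lies in the spectrum of the Laplacian on the $L^2$ forms of some degree
on $X$.
\end{theorem}

This decides exactly how far Theorem~\ref{hrs} extends:

\begin{theorem}\label{main2}
Let $G$ be finitely presented, with $H_k(G,\ell^2(G))=0$ for $k\le 2$.
There is a closed smooth $n$-manifold $M$ with $\pi_1(M)=G$ and
$H_k(M,\ell^2(G))=0$ for all $k$ if and only if $n\ge5$.
\end{theorem}

\begin{remark}
The step from $n=6$ to $n=5$ is a general position argument. The
reduction of Theorem~\ref{main1} to contractible $X$ is also short
(Lemma~\ref{contractible}), and the substance of the paper is the
contractible case. We obtain nothing about aspherical manifolds of
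dimension five or more, and the proof uses the smooth structure.
\end{remark}

The proof assumes a spectral gap and uses it twice. First we use it to
construct an unbounded isometric action of $G$ on a Hilbert space $H$,
whose linear part is dominated by the regular representation. Then we
use it to construct a Dirac monopole along a curve in $X$. The monopole
is an almost flat line bundle on a large region, and it gives a twisted
signature operator with non-zero index. This is not yet a contradiction.
Twisting by an almost flat bundle preserves the gap on balls, but zero
modes may appear which are spread over expanders in $G$. We add a
Clifford potential which confines such modes to bounded subsets of $H$,
and prove that each confined mode is then attached to centres drawn from
finitely many $G$-orbits in $H$. Sorting the centres into those inside
and those outside a large sphere gives a perturbation which removes all
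the zero modes, and this contradicts the index computation.

Several ingredients are borrowed. The use of almost flat bundles is
Gromov's \cite{Gromov93}. Clifford potentials on Hilbert space come from
Higson and Kasparov \cite{HK} and Yu \cite{Yu00}, where the action or
embedding is proper; ours need not be. The construction of a cocycle as
a rescaled limit is a familiar device (see \cite{Shalom}), and related
links between property (T), coboundary expansion and hyperbolicity
appear in \cite{BS,KN}. The main new tool is Theorem~\ref{centres}, on
the centres. It is in the spirit of the malnormality results for
$\ell^2$-cocycles in \cite{PT}, and its proof uses the Gaussian
observations that underlie stochastic localization \cite{Eldan}.

\section{Homological Preliminaries}
\label{homsec}

Throughout this section $X$ is a simply connected Riemannian
$4$-manifold with a proper, cocompact, isometric action of a discrete
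group $G$, and \emph{we assume that zero is not in the spectrum of the
Laplacian in any degree}. In particular $X$ is not compact.

Fix a $G$-invariant smooth triangulation \cite{Illman}. By the de Rham
theorem for unreduced $L^2$-cohomology \cite{GKS}, the complex
$C^*_{(2)}$ of square-summable simplicial cochains is exact. So there is
a constant $C$ such that each cocycle $z\in C^*_{(2)}$ has a primitive
of norm at most $C\|z\|$. In degree zero this says that the
$1$-skeleton, and hence $G$, is not amenable. Note that an
integer-valued cochain in $C^*_{(2)}$ has finite support.

\begin{lemma}\label{contractible}
The manifold $X$ is contractible.
\end{lemma}

\begin{proof}
By Poincar\'e duality and the Hurewicz theorem it suffices to show that
$H^1_c(X,\Z)$ and $H^2_c(X,\Z)$ vanish. A finitely supported integral
$1$-cocycle is $d\phi$ for some real $\phi\in C^0_{(2)}$. Modulo $\Z$
the function $\phi$ is constant, and it tends to zero, so it is
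integer-valued.

A finitely supported integral $2$-cocycle is $d\eta$ for some real
$\eta\in C^1_{(2)}$. Modulo $\Z$ the cochain $\eta$ is closed, and so
equal to $d\theta$ for a function $\theta$ from the vertices to $\R/\Z$.
The function $u=e^{2\pi i\theta}$ has square-summable coboundary, so it
differs from a constant by a square-summable function. After adding a
constant to $\theta$ we may assume that $u-1$ is square-summable. Then
$\theta$ lifts to a real $\phi\in C^0_{(2)}$, and $\eta-d\phi$ is a
finitely supported integral primitive of $d\eta$.
\end{proof}

Recall that a unitary representation of $G$ is \emph{tempered} if it is
weakly contained in the regular representation.

\begin{definition}
An orthogonal representation $\pi$ of $G$ on a separable real Hilbert
space $H$ is \emph{dominated} if there are a tempered representation
$\pi_0$ on a separable Hilbert space $H_0$ and an equivariant map
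$\xi\mapsto|\xi|$ from $H$ to $H_0$ such that
$$
\bigl\||\xi|\bigr\|=\|\xi\|\quad\text{and}\quad
\bigl\||\xi|-|\xi'|\bigr\|\le\|\xi-\xi'\|.
$$
\end{definition}

The map is not required to be linear; in our example it is the pointwise
absolute value. Here is the goal of the section.

\begin{theorem}\label{cocycle}
The group $G$ has an action by affine isometries on a separable real
Hilbert space, with unbounded orbits and dominated linear part.
\end{theorem}

We first find circle-valued $1$-cochains which are nearly flat but far
from trivial. For a real cochain $\eta$, let $\{\eta\}$ be the cochain
with values in $(-\frac12,\frac12]$ which is congruent to $\eta$ modulo
$\Z$.

\begin{lemma}\label{unstable}
There are real cochains $\eta_n\in C^1_{(2)}$, numbers $E_n>0$ and a
constant $C_1$ such that, for all large $n$,
\begin{itemize}
\item[(a)] $\|\eta_n\|\le C_1E_n$, and $\|\{d\eta_n\}\|/E_n\to0$;
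\item[(b)] $\|\{\eta_n+d\phi\}\|\ge E_n/C_1$ for all real
$\phi\in C^0_{(2)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $X$ is contractible and the action is cocompact, $X$ is uniformly
contractible. Hyperbolic groups have finite asymptotic dimension
\cite{Roe}, so by Theorem~\ref{yu} the group $G$ is not hyperbolic.

We use Gersten's theorem \cite{Gersten}, in the form given in
\cite[Theorem~2.30]{GM}: if a simply connected $2$-complex has attaching
maps of bounded length, and each edge loop bounds a $2$-chain whose
$\ell^1$-norm is at most a constant times its length, then the
$1$-skeleton is hyperbolic. Applied to the cell structure dual to our
triangulation, it shows that for each $n$ there is a simple edge loop
all of whose integral fillings have $\ell^1$-norm greater than $n$ times
its length. By duality this loop is a non-zero $3$-cochain $z_n$ with
values in $\{0,\pm1\}$, and its fillings are the finitely supported
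integral $2$-cochains $y$ with $dy=z_n$. For each of them,
$$
\|y\|^2\ge\|y\|_{\ell^1}\ge n\|z_n\|^2 .
$$

Choose such a filling $y_n$ of least $\ell^2$-norm and put
$E_n=\|y_n\|$. Choose a real $y_n'\in C^2_{(2)}$ with $dy'_n=z_n$ and
$\|y'_n\|\le C\|z_n\|$, so that $\|y_n'\|/E_n\to0$. Finally choose
$\eta_n$ with $d\eta_n=y_n-y_n'$ and $\|\eta_n\|\le C\|y_n-y_n'\|$. This
gives (a). Given $\phi$, the cochain
$j=\eta_n+d\phi-\{\eta_n+d\phi\}$ is integral and square-summable, so
$$
y_n-dj=y_n'+d\{\eta_n+d\phi\}
$$
is another filling. By minimality
$E_n\le\|y_n'\|+\|d\|\,\|\{\eta_n+d\phi\}\|$, which gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cocycle}.]
Let $F\to G$, $w\mapsto\bar w$, be a surjection from a finitely
generated free group. Fix a vertex $o$, and for each free generator $s$
an edge path from $o$ to $\bar so$. Concatenating translates gives a
path $p_w$ from $o$ to $\bar wo$ for each $w\in F$. The formula
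$$
(T_{n,w}\xi)(g)=e^{2\pi i\eta_n(gp_w)}\,\xi(g\bar w)
$$
defines an action of $F$ on the complex functions on $G$, which is
unitary on $\ell^2(G)$. Put $\beta_n(w)=(T_{n,w}1-1)/E_n$. Then
$$
\beta_n(ww')=\beta_n(w)+T_{n,w}\beta_n(w'),
$$
and by (a) the sequence $\beta_n(w)$ is bounded in $\ell^2(G)$ for each
$w$. If $\bar w=e$, then $p_w$ bounds a finite integral $2$-chain, and
(a) shows that $\beta_n(w)\to0$.

Fix a free ultrafilter, along which all limits in this proof are now
taken. On the Hilbert space ultrapower of $\ell^2(G)$ we obtain a
representation $\pi$ of $F$ and a cocycle $\beta$ which vanishes on the
kernel of $F\to G$. Let $H$ be the closed real span of $\beta(F)$. The
cocycle identity shows that $H$ is invariant, that $\beta(w)$ depends
only on $\bar w$, and that the kernel acts trivially on $H$. Thus
$\xi\mapsto\pi(w)\xi+\beta(w)$ is an affine isometric action of $G$ on
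$H$. The pointwise absolute value maps $H$ equivariantly to the
ultrapower of the right regular representation, which is tempered. So
$\pi$ is dominated.

Suppose that the orbits are bounded. Then there is a fixed point,
represented by a bounded sequence $\xi_n$, and the functions
$u_n=1+E_n\xi_n$ satisfy $\|T_{n,w}u_n-u_n\|=o(E_n)$ for every $w$.
Taking absolute values, the square-summable function $|u_n|-1$ is moved
by $o(E_n)$ under right translation by each generator. Since $G$ is not
amenable, $\||u_n|-1\|=o(E_n)$. We may therefore replace $u_n$ by
$u_n/|u_n|$ (taken to be $1$ where $u_n=0$). It then has the form
$e^{2\pi i\phi_n}$ with $\phi_n\in\ell^2(G)$ real, and for each $w$ the
function
\begin{equation}\label{nearlyparallel}
g\mapsto\bigl\{\eta_n(gp_w)+\phi_n(g\bar w)-\phi_n(g)\bigr\}
\end{equation}
has $\ell^2$-norm $o(E_n)$.

For each vertex $x$ choose $g_x\in G$ and an edge path $q_x$ from $g_xo$
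to $x$, of uniformly bounded length. Define $\phi'_n\in C^0_{(2)}$ by
$\phi_n'(x)=\phi_n(g_x)-\eta_n(q_x)$. For an edge $\epsilon$ from $x$ to
$x'$,
$$
(\eta_n+d\phi_n')(\epsilon)
=\eta_n(q_x+\epsilon-q_{x'})+\phi_n(g_{x'})-\phi_n(g_x).
$$
There is a word $w$, from a fixed finite list, with
$\bar w=g_x^{-1}g_{x'}$. The cycle $q_x+\epsilon-q_{x'}-g_xp_w$ bounds
the $g_x$-translate of one of finitely many integral $2$-chains. So (a)
and the estimate for \eqref{nearlyparallel} give
$\|\{\eta_n+d\phi_n'\}\|=o(E_n)$, contrary to (b).
\end{proof}

\section{Measure-Theoretic Preliminaries}
\label{measuresec}

In this section $G$ is any group with a finite symmetric generating set
$S$ containing the identity. We write $B_N$ for the ball of radius $N$
about the identity in the left-invariant word metric, and
$$
|\nabla\phi|^2(g)=\sum_{s\in S}\|\phi(gs)-\phi(g)\|^2 .
$$
We suppose that $G$ acts by affine isometries on a separable real
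Hilbert space $H$, with dominated linear part $\pi$, and we put
$f(g)=g\cdot0$.

\begin{definition}
Fix a finite set $Z\subset H$, a number $\delta>0$ and a point $v\in H$.
An element $g\in G$ is \emph{stable} if there is a point $z\in H$ such
that, for every $s\in S$, we have $z\in gsZ$ and
$$
\|z-v\|^2+\delta<\|z'-v\|^2\quad\text{for all other }z'\in gsZ .
$$
\end{definition}

Thus the point of $gZ$ closest to $v$ wins by a definite margin, and
does not change when $g$ is replaced by a neighbour. We think of it as a
centre. The next theorem applies to measures which are concentrated in a
bounded part of $H$ and expand on all small subsets of $G$.

\begin{theorem}\label{centres}
Given $A,r,\varepsilon>0$, there are a non-empty finite set
$Z\subset H$, a number $\delta>0$ and an integer $N$ with the following
property. Let $v\in H$, and let $\mu$ be a probability measure on $G$
such that
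\begin{itemize}
\item[(a)] $\sum_g\phi(g)^2\mu(g)\le A\sum_g|\nabla\phi|^2(g)\mu(g)$ for
every real function $\phi$ supported in a ball $yB_N$;
\item[(b)] $\sum_g\min(\|f(g)-v\|,N)^2\mu(g)\le r^2$.
\end{itemize}
Then the stable elements have $\mu$-measure at least $1-\varepsilon$.
\end{theorem}

We shall study the limits of the distributions of $g^{-1}v$ as
$N\to\infty$. By a \emph{cylinder function} on $H$ we mean a bounded
continuous function of finitely many continuous linear functionals. Let
$\mathcal P$ be the set of Borel probability measures $\nu$ on $H$ with
$\int\|w\|^2d\nu\le r^2$, with the topology of convergence on cylinder
functions. Because of the moment bound, this is the same as convergence
of the finite-dimensional marginals in a fixed orthonormal basis. So
$\mathcal P$ is compact and metrizable, by Prokhorov's theorem and
Fatou's lemma.

For a representation $\pi'$ and a bounded Borel map $\xi$ from $H$ to
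its Hilbert space, consider the inequality
\begin{equation}\label{hardy}
\int\|\xi(w)\|^2\,d\nu(w)\le
A\sum_{s\in S}\int\|\pi'(s)\xi(s^{-1}w)-\xi(w)\|^2\,d\nu(w).
\end{equation}
Let $\lambda_G$ be the left regular representation on $\ell^2(G,\C^k)$.
Call $\xi$ \emph{elementary} if it is a finite sum of cylinder functions
times finitely supported vectors in $\ell^2(G,\C^k)$, for some $k$. Let
$\mathcal N$ be the set of $\nu\in\mathcal P$ which satisfy
\eqref{hardy} for $\pi'=\lambda_G$ and all elementary $\xi$. It is
closed, and therefore compact.

\begin{lemma}\label{extend}
If $\nu\in\mathcal N$, then \eqref{hardy} holds for every bounded Borel
map $\xi$ into a separable tempered representation, and for every
bounded Borel map $\xi$ into $(H,\pi)$.
\end{lemma}

\begin{proof}
Both sides of \eqref{hardy} are continuous in $\xi$ for the $L^2$-norm
of the measure $\sum_{s\in S}s_*\nu$, and cylinder functions are dense
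for this norm. So \eqref{hardy} holds for all bounded Borel maps into
$\ell^2(G,\C^k)$. Now let $\pi'$ be tempered. We may assume that $\xi$
takes finitely many values $\xi_i$. Both sides then depend continuously
on the numbers $\langle\pi'(s)\xi_i,\xi_j\rangle$, and by weak
containment these can be approximated simultaneously by the
corresponding numbers for vectors in some $\ell^2(G,\C^k)$. For a map
into $(H,\pi)$, apply what we have proved to $w\mapsto|\xi(w)|$.
\end{proof}

The next lemma uses only that $G$ acts by isometries. It provides a
nearly equivariant way of choosing a second point close to a given one.

\begin{lemma}\label{kernel}
Let $\nu$ be a quasi-invariant Borel probability measure on $H$. There
are measurable families of probability measures $m_\tau(w)\ll\nu$, for
$w\in H$ and $\tau>0$, such that for every $s\in G$,
$$
\lim_{\tau\to\infty}\int
\|s_*m_\tau(s^{-1}w)-m_\tau(w)\|_{L^1}\,d\nu(w)=0 .
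$$
\end{lemma}

\begin{proof}
Use coordinates in an orthonormal basis. Let $W_i$ be independent
standard Gaussian variables, and put $W(x)=\sum x_iW_i$. Let
$\Pi^\nu_\tau(w)$ be the random probability measure proportional to
$$
\exp\bigl(\sqrt\tau\,W(w'-w)-\tfrac\tau2\|w'-w\|^2\bigr)\,d\nu(w').
$$
The total mass of the displayed measure has expectation one, so this
makes sense almost surely. Put $m_\tau^\nu(w)=\E\,\Pi^\nu_\tau(w)$. The
formula involves only differences of points, and the law of $W$ is
invariant under orthogonal maps. Hence
$$
s_*m^\nu_\tau(s^{-1}w)=m_\tau^{J\nu}(w),
\qquad\text{where } J=ds_*\nu/d\nu>0 .
$$

Now let $w$ be random with law $\nu$, independent of $W$, and let $Y$ be
the sequence $Y_i=w_i+W_i/\sqrt\tau$. By the Cameron--Martin formula and
Bayes' rule, $\Pi^\nu_\tau(w)$ is the conditional law of $w$ given $Y$.
Consequently
$$
\Pi_\tau^{J\nu}(w)=(J/J_\tau)\,\Pi^\nu_\tau(w),
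\qquad\text{where } J_\tau=\E[J(w)\mid Y],
$$
and
$$
\int\|m^{J\nu}_\tau(w)-m^\nu_\tau(w)\|_{L^1}\,d\nu(w)
\le2\,\E\bigl(1-J(w)/J_\tau\bigr)_+ .
$$
If $J'$ is a bounded Lipschitz function of finitely many coordinates,
then $\E|J'(w)-J'(Y)|\to0$, and so $\E[J'(w)\mid Y]\to J'(w)$ in $L^1$.
Such functions are dense in $L^1(\nu)$ and conditional expectations are
contractions, so $J_\tau\to J(w)$ in $L^1$. Since $J>0$, the right side
above tends to zero by bounded convergence.
\end{proof}

\begin{lemma}\label{atomic}
Every $\nu\in\mathcal N$ is purely atomic.
\end{lemma}

\begin{proof}
Let $H'$ be the complement of the orbits of the atoms of $\nu$, and
suppose that $\nu(H')>0$. Let $\nu'$ be a probability measure which is a
combination, with positive coefficients, of all the translates of
$\nu|_{H'}$. It is quasi-invariant and has no atoms. Apply
Lemma~\ref{kernel} to $\nu'$, and let $p_\tau(w,\cdot)$ be the density
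of $m_\tau(w)$.

Let $\pi'$ be the tensor product of the Koopman representation on
$L^2(\nu')$ with $\pi_0$. It is tempered, by Fell's absorption
principle. For $w\in H'$ define a unit vector
$\xi_\tau(w)\in L^2(\nu',H_0)$ by
$$
\xi_\tau(w)(w')=\sqrt{p_\tau(w,w')}\;
\left|\frac{w'-w}{\|w'-w\|}\right| .
$$
This is defined for almost every $w'$ because $\nu'$ has no atoms. Put
$\xi_\tau=0$ outside $H'$. The second factor is exactly equivariant, so
for $w\in H'$,
$$
\|\pi'(s)\xi_\tau(s^{-1}w)-\xi_\tau(w)\|^2
\le\|s_*m_\tau(s^{-1}w)-m_\tau(w)\|_{L^1}.
$$
The right side is bounded and tends to zero in $\nu'$-measure, and
$\nu|_{H'}\ll\nu'$. Letting $\tau\to\infty$ in \eqref{hardy} gives
$\nu(H')=0$.
\end{proof}

Let $\mathcal G(Z,\delta)$ be the set of $w\in H$ for which the identity
element is stable when $v=w$. Then $g$ is stable for $v$ exactly when
$g^{-1}v\in\mathcal G(Z,\delta)$. This set is a finite union of finite
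intersections of open half-spaces, so
$\nu\mapsto\nu(\mathcal G(Z,\delta))$ is lower semicontinuous on
$\mathcal P$. If $Z_0$ is finite, $Z=SZ_0$, and $\delta$ is less than
the squared distance between any two distinct points of $Z$, then
\begin{equation}\label{contains}
Z_0\subset\mathcal G(Z,\delta).
\end{equation}

\begin{lemma}\label{uniform}
For each $\varepsilon>0$ there is a finite set $Z_0\subset H$ such that
$\nu(Z_0)>1-\varepsilon$ for every $\nu\in\mathcal N$.
\end{lemma}

\begin{proof}
By compactness it suffices to find such a set for a neighbourhood of a
given $\nu_0\in\mathcal N$. Put $\varepsilon'=\varepsilon/(4A|S|)$. By
Lemma~\ref{atomic} and \eqref{contains} there are $Z$ and $\delta$ with
$\nu_0(\mathcal G(Z,\delta))>1-\varepsilon'$, and the same inequality
holds for all $\nu\in\mathcal N$ near $\nu_0$.

Let $z(w)$ be a Borel choice of a point of $Z$ nearest to $w$. Define
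$\xi(w)$ to be the unit vector in the direction of $w-z(w)$, or zero if
$w\in Z$. For $w\in\mathcal G(Z,\delta)$ we have
$z(s^{-1}w)=s^{-1}z(w)$, and so $\pi(s)\xi(s^{-1}w)=\xi(w)$, for all
$s\in S$. Lemma~\ref{extend} now gives
$$
\nu(H\setminus Z)\le4A|S|\,\nu\bigl(H\setminus\mathcal G(Z,\delta)\bigr)
<\varepsilon . \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{centres}.]
By Lemma~\ref{uniform} and \eqref{contains}, choose $Z\ne\emptyset$ and
$\delta$ such that $\nu(\mathcal G(Z,\delta))>1-\varepsilon$ for all
$\nu\in\mathcal N$. Suppose that for every $N$ there is a counterexample
$(v_N,\mu_N)$, and let $\nu_N$ be the image of $\mu_N$ under
$g\mapsto g^{-1}v_N$.

Let $\xi$ be elementary, with values supported in $B_N$. Each coordinate
of the function $g\mapsto\lambda_G(g)\xi(g^{-1}v_N)$ is supported in a
ball of radius $N$. Apply (a) to the real and imaginary parts of these
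coordinates and add. The result is \eqref{hardy} for $\nu_N$ and $\xi$.

Since $\|g^{-1}v\|=\|v-f(g)\|$, condition (b) shows that radial
retraction onto the ball of radius $N$ carries $\nu_N$ into
$\mathcal P$, and moves a set of measure at most $r^2/N^2$. So a
subsequence of the $\nu_N$ converges on cylinder functions to some
$\nu\in\mathcal P$, and by the previous paragraph $\nu\in\mathcal N$.
But then $\nu_N(\mathcal G(Z,\delta))>1-\varepsilon$ for large $N$ in
the subsequence, which is a contradiction.
\end{proof}

\section{Analytic Preliminaries}
\label{analyticsec}

We return to the manifold $X$ of Section~\ref{homsec}, now known to be
contractible. Choose $\lambda>0$ so that
$\|(d+d^*)\xi\|\ge\lambda\|\xi\|$ for all forms $\xi$ in the domain of
$d+d^*$.

Fix a point $o$ and a non-negative $\chi\in C_c^\infty(X)$, with
$\chi(o)>0$, whose translates $\chi_g$ sum to one. Let $F_g$ be the
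support of $\chi_g$. From now on $S$ is the generating set
$\{s:F_s\cap F_e\neq\emptyset\}$, and $d(g,g')$ is its word metric. A
function $\phi$ from $G$ to a Euclidean space extends to $X$ by
$\tilde\phi=\sum_g\phi(g)\chi_g$. Put
$[\phi](g)=\max_{s\in S}\|\phi(gs)-\phi(g)\|$. Then
\begin{equation}\label{interp}
\|\tilde\phi-\phi(g)\|\le[\phi](g)\quad\text{and}\quad
|d\tilde\phi|\le C_0[\phi](g)\qquad\text{on }F_g,
\end{equation}
where $|d\tilde\phi|$ is the Hilbert--Schmidt norm and $C_0$ does not
depend on the target.

Choose a smooth arc from $o$ to $so$ for each $s\in S$. A path $(g_j)$
in the Cayley graph then determines a curve in $X$, which we denote by
the same letter as the path.

\begin{lemma}\label{green}
There are $\kappa,C>0$ with the following property. Let
$\gamma=(g_j)_{j\in\Z}$ be a path for which
$\Theta(g)=\sum_je^{-\kappa d(g,g_j)}$ is finite. Then there is a real
current $c$ of degree two, smooth outside $\gamma$, such that $dc$ is
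the current of integration over $\gamma$. If $\Theta(g)\le1/C$, then
$F_g$ has distance at least one from $\gamma$ and $|c|\le C\Theta(g)$ on
$F_g$.
\end{lemma}

\begin{proof}
Conjugating $d+d^*$ by $e^{\kappa_0p}$, where $p$ is a bounded function
with $|dp|\le1$, changes it by an operator of norm at most $\kappa_0$.
For $\kappa_0\le\lambda/2$ it therefore stays uniformly invertible. It
follows that the $L^2$ operator norm of $\Delta^{-1}$ between two sets
decays exponentially in their distance. By elliptic regularity the
kernel of $\Delta^{-1}$ and its derivatives decay exponentially, at a
common rate, at distance at least one from the diagonal. This determines
$\kappa$.

Let $\delta_j$ be the current of integration over the $j$th arc of
$\gamma$, and put $c=\sum_jd^*\Delta^{-1}\delta_j$. On a compact set all
but finitely many terms are smooth, and their sum converges with all
derivatives. The stated estimate follows from the kernel estimate. If
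$\delta=\sum_{|j|\le n}\delta_j$, then
$dd^*\Delta^{-1}\delta=\delta-d^*\Delta^{-1}d\delta$. Here $d\delta$ is
the difference of two point masses which recede to infinity with $n$, so
the last term tends to zero locally uniformly.
\end{proof}

The curve $\gamma$ is a closed subset of $X$. The periods of the closed
form $c$ on $X\setminus\gamma$ are linking numbers with $\gamma$, and
hence are integers. So $c$ is the first Chern form of a Hermitian line
bundle $L$ with connection on $X\setminus\gamma$. This is the
\emph{monopole} along $\gamma$. We next arrange that it is almost flat
on a thick shell around a place where $\gamma$ crosses a sphere in
Hilbert space.

\begin{proposition}\label{monopole}
Let $f$ be an unbounded map from $G$ to a Hilbert space, with $f(e)=0$
and $[f]\le1$. Given $B\ge1$ and $\varepsilon_1>0$, there are numbers
$R,\ell>B$, a geodesic $\sigma=(g_0,\dots,g_T)$ in $G$ with $g_0=e$ and
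$\|f(g_T)\|\ge2\ell$, and an extension of $\sigma$ by two infinite tails
to a path $\gamma$ as in Lemma~\ref{green}, such that the following
hold, where $h(g)=\|f(g)\|-\ell$.
\begin{itemize}
\item[(a)] If $d(g,\sigma)\ge R-B$, then $F_g$ does not meet $\sigma$.
\item[(b)] If $|h(g)|\le B$ and $d(g,\sigma)\le R+B$, then $F_g$ does
not meet the tails.
\item[(c)] If $|h(g)|\le B$ and $|d(g,\sigma)-R|\le B$, then $F_g$ has
distance at least one from $\gamma$, and $|c|\le\varepsilon_1$ on $F_g$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\Theta=\Theta_\sigma+\Theta_{\mathrm{tails}}$. It suffices to
make $\Theta_\sigma$ small on the set in (a) and
$\Theta_{\mathrm{tails}}$ small on the set in (b). If $g_i$ is a point
of the geodesic $\sigma$ closest to $g$, then
$d(g,g_j)\ge\frac13(d(g,\sigma)+|i-j|)$. So
$\Theta_\sigma(g)\le Ce^{-\kappa d(g,\sigma)/3}$, and we can choose $R$
independently of $\sigma$.

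The tails will be sample paths of the simple random walk $(x_i)$ on $G$.
Its Markov operator has norm $\theta<1$, because $G$ is not amenable.
Thus for $y\in G$ and $\alpha>0$ the probability that
$d(y,x_i)\le\alpha i$ is at most $\theta^i|S|^{\alpha i}$. Taking
$\alpha$ small, we find that $\E\,e^{-\kappa d(y,x_i)}$ decays
exponentially in $i$, uniformly in $y$. It is also at most
$e^{-\kappa(d(y,x_0)-i)}$. Splitting the sum at $i=d(y,x_0)/2$ gives
constants $C,\kappa'>0$ with
\begin{equation}\label{walk}
\E\sum_{i\ge0}e^{-\kappa d(y,x_i)}\le Ce^{-\kappa'd(y,x_0)}.
\end{equation}

Given a large $\ell$, choose $\sigma$ using the unboundedness of $f$.
Then $h(g_0)=-\ell$ and $h(g_T)\ge\ell$. Each $g$ as in (b) lies within
$R+B$ of some $g_j$ with $|h(g_j)|\le R+2B$, and so with $j$ in the
non-empty set
$$
J=\{j:\min(j,T-j)\ge\ell-R-2B\}.
$$
By \eqref{walk} there are tails, starting at $g_0$ and $g_T$, for which
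$$
\sum_{j\in J}\Theta_{\mathrm{tails}}(g_j)\le C'e^{-\kappa'(\ell-R-2B)},
$$
with $C'$ independent of $\ell$. In particular $\Theta$ is finite. For
$g$ as in (b), $\Theta_{\mathrm{tails}}(g)$ is at most $e^{\kappa(R+B)}$
times this bound, which tends to zero as $\ell\to\infty$.
\end{proof}

Give $Y=X\setminus\gamma$ a complete metric which is at least as large
as the given one, and agrees with it at distance at least $\frac12$ from
$\gamma$. Enlarging the metric only improves the derivative bound in
\eqref{interp}. Let $D$ be the signature operator of $Y$ with
coefficients in $L$. It retains the spectral gap on balls where $L$ is
almost flat:

\begin{lemma}\label{localgap}
For each $N$ there are $N'\ge N$ and $\varepsilon_1>0$, independent of
$\gamma$, with the following property. Let $y\in G$. Suppose that for
every $g\in yB_{N'}$ the set $F_g$ has distance at least one from
$\gamma$, and $|c|\le\varepsilon_1$ on $F_g$. Then
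$\|D\xi\|\ge\frac34\lambda\|\xi\|$ for all $\xi$ in the domain of $D$
which are supported in $\bigcup_{g\in yB_N}F_g$.
\end{lemma}

\begin{proof}
By translation we may assume that $y=e$. Choose a smooth contraction of
$X$. For some $N'$ it carries a compact neighbourhood of
$\bigcup_{g\in B_N}F_g$ to a point within $\bigcup_{g\in B_{N'}}F_g$.
Parallel transport along the tracks of the contraction trivializes $L$
on that neighbourhood, with a connection form bounded by
$C_N\varepsilon_1$. For small $\varepsilon_1$, the operator $D$ there
differs from $d+d^*$ by an endomorphism of norm at most $\lambda/4$.
\end{proof}

Finally we add potentials. Let $U$ be an even-dimensional Euclidean
space. It acts on its graded spinor module by odd self-adjoint operators
$\cl(u)$ with $\cl(u)^2=\|u\|^2$. For a bounded smooth map
$\Phi\colon Y\to U$ with bounded derivative, consider the odd
self-adjoint operator
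$$
D_\Phi=D\hot1+1\hot\cl(\Phi).
$$
The anticommutator of $D\hot1$ with $1\hot\cl(\Phi)$ is a bundle
endomorphism. It is a sum of four terms, of norms $\|\nabla_i\Phi\|$, so
its norm is at most $2|d\Phi|$, \emph{whatever the dimension of $U$}.
Hence if $|d\Phi|\le\lambda^2/8$, then
\begin{equation}\label{square}
\|D_\Phi\xi\|^2\ge\|D\xi\|^2+\int_Y\|\Phi\|^2|\xi|^2
-\tfrac14\lambda^2\|\xi\|^2 .
\end{equation}
In this case $D_\Phi$ is Fredholm if $\|\Phi\|\ge\lambda$ outside a
compact subset of $Y$, and invertible if $\|\Phi\|\ge\lambda$
everywhere.

Suppose that $D_\Phi\psi=0$, and let $\Psi$ be a second potential. The
anticommutator of $D_\Phi$ with $1\hot\cl(\Psi)$ has expectation zero in
$\psi$, and so
\begin{equation}\label{virial}
\int_Y\langle\Phi,\Psi\rangle|\psi|^2\le\int_Y|d\Psi|\,|\psi|^2 .
\end{equation}

We also need the even-dimensional Callias index theorem \cite{Bunke,GH}.
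Under the Fredholm conditions just given, it says that the graded index
of $D_\Phi$ is the pairing of the $K$-homology class of $D$ with the
pull-back by $\Phi$ of the Bott class of $U$. When $U=\R^2$, the
Atiyah--Singer formula for the signature operator evaluates this pairing
as
\begin{equation}\label{callias}
\Index(D_\Phi)=\pm4\int_Y\Phi^*\omega_0\wedge c ,
\end{equation}
where $\omega_0$ is a $2$-form of integral one supported near the origin
of $\R^2$.

\section{Proof of the Main Theorems}

By Lemma~\ref{contractible} and Theorem~\ref{cocycle}, a counterexample
to Theorem~\ref{main1} would contradict the following statement.

\begin{theorem}\label{actual}
Let a discrete group $G$ act properly, cocompactly and isometrically on
a contractible Riemannian $4$-manifold $X$. Suppose that $G$ also acts
by affine isometries on a separable real Hilbert space $H$, with
unbounded orbits and dominated linear part. Then zero lies in the
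spectrum of the Laplacian on the forms of $X$.
\end{theorem}

We assume the contrary, so that Section~\ref{analyticsec} applies. Put
$f(g)=g\cdot0$, and rescale $H$ so that $[f]\le1$.

\begin{notation}\label{constants}
The constants are chosen in the following order. First put
$$
t=\frac{\lambda^2}{32C_0},\qquad m=\frac\lambda t,\qquad
r^2=\frac{m^2}4+32,\qquad A=2+\frac{8C_0^2}{\lambda^2},
$$
and choose $\varepsilon>0$ with $t(1-\varepsilon)>2C_0\varepsilon$.
Theorem~\ref{centres} provides $Z$, $\delta$ and $N$. Increasing $N$
only strengthens the hypotheses of that theorem, so we may assume that
$N\ge m+3$. Lemma~\ref{localgap} provides $N'$ and $\varepsilon_1$. Put
$$
a=1+\max_{z\in Z}\|z\|\qquad\text{and}\qquad B=a+m+3+N+N'.
$$
Proposition~\ref{monopole} now provides $R$, $\ell$, $h$, $\sigma$ and
$\gamma$, and with them $Y$ and $D$.
\end{notation}

Our potential is assembled from four bounded functions on $G$. The first
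two are
$$
k=\sgn(h)\min\bigl((|h|-a)_+,N\bigr)\qquad\text{and}\qquad
\rho=\min\bigl(d(\cdot,\sigma)-R,N\bigr),
$$
where $\sgn(0)=1$. Only finitely many $g$ have $\rho(g)<N$. Let
$V\subset H$ be a subspace of finite even dimension containing their
images under $f$. The third function, $f_V\colon G\to V$, is the
composition of $f$ with the nearest-point projection onto the convex
hull of those images. The fourth records on which side of the sphere of
radius $\ell$ the centre lies. For $v\in V$ it is
$$
q_v(g)=\frac{\sum_{z\in gZ}p_z\sgn(\|z\|-\ell)}{\sum_{z\in gZ}p_z},
\qquad
p_z=\Bigl(\delta+\min_{z'\in gZ}\|z'-v\|^2-\|z-v\|^2\Bigr)_+ .
$$

\begin{lemma}\label{sign}
The function $q_v$ has values in $[-1,1]$, and is continuous in $v$
uniformly over $G$. Moreover:
\begin{itemize}
\item[(a)] $\tilde k\,\tilde q_v\ge0$ everywhere;
\item[(b)] if $g$ is stable for $v$, then $\tilde q_v^{\,2}=1$ and
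$d\tilde q_v=0$ on $F_g$.
\end{itemize}
\end{lemma}

\begin{proof}
The denominator is at least $\delta$, and each $p_z$ is Lipschitz in $v$
with constant twice the diameter of $Z$. This gives the continuity. If
$\tilde k(x)>0$, then $h(g)>a$ for some $g$ with $\chi_g(x)>0$. So
$h(g')>a-1$ whenever $\chi_{g'}(x)>0$. The set $g'Z$ lies within $a-1$
of $f(g')$, and therefore outside the sphere of radius $\ell$. Hence
$\tilde q_v(x)=1$. The case $\tilde k(x)<0$ is similar. If $g$ is
stable, with centre $z$, then $q_v(gs)=\sgn(\|z\|-\ell)$ for all
$s\in S$, and (b) follows from \eqref{interp}.
\end{proof}

For $\tau\in[0,1]$ and $v\in V$, define maps to $\R^2\oplus V$ by
$$
P_{\tau,v}=(k+\tau q_v,\ \rho,\ \tau f_V-v)\qquad\text{and}\qquad
\Phi_{\tau,v}=t\,\widetilde P_{\tau,v}.
$$
We have $[P_{\tau,v}]\le4$, so $|d\Phi_{\tau,v}|\le\lambda^2/8$ and
\eqref{square} applies. Suppose that $\|\Phi_{\tau,v}(x)\|<\lambda$ at a
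point $x\in F_g$. By Lemma~\ref{sign}(a), both $|\tilde k(x)|$ and
$|\tilde\rho(x)|$ are less than $m$, and hence
\begin{equation}\label{window}
|h(g)|<a+m+1\qquad\text{and}\qquad|d(g,\sigma)-R|<m+1 .
\end{equation}
There are finitely many such $g$, and by Proposition~\ref{monopole}(c)
their sets $F_g$ are compact subsets of $Y$. So all the operators
$D_{\Phi_{\tau,v}}$ are Fredholm.

\begin{lemma}\label{zeromode}
For some $v\in V$ the operator $D_{\Phi_{1,v}}$ has non-zero kernel.
\end{lemma}

\begin{proof}
The operators $D_{\Phi_{\tau,v}}$ differ from $D\hot1$ by bounded
operators which are norm-continuous in $(\tau,v)$. They are invertible
when $\|v\|\ge m+\sup\|f_V\|$. So for each $\tau$ they define an index
class in the compactly supported $K$-theory group $K^0_c(V)\cong\Z$, and
this class is independent of $\tau$. We need only show that it is
non-zero.

Put $\Phi_*=t(\tilde k,\tilde\rho)$. For $\tau=0$ the family is
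$D_{\Phi_*}\hot1-t\,(1\hot\cl(v))$. It is invertible on the complement
of the kernel of $D_{\Phi_*}\hot1$, so its class is
$\Index(D_{\Phi_*})$ times a Bott generator.

To compute this index, let $\alpha$ be a smooth function of integral one
supported in $(-1,1)$, and put $\theta(y)=\int_y^\infty\alpha$. The
$1$-form
$$
\omega=\theta(\tilde\rho)\,\alpha(\tilde k)\,d\tilde k
$$
on $X$ has compact support. This support misses the tails of $\gamma$,
by Proposition~\ref{monopole}(b). The form
$d\omega=\alpha(\tilde k)\alpha(\tilde\rho)\,d\tilde k\wedge
d\tilde\rho$ can be used as $\Phi_*^*\omega_0$ in \eqref{callias}. Along
$\sigma$ we have $\theta(\tilde\rho)=1$, by
Proposition~\ref{monopole}(a), while $\tilde k$ runs from a value below
$-1$ to a value above $1$. Therefore
$$
\int_Yd\omega\wedge c=\pm\int_\gamma\omega
=\pm\int_\sigma\alpha(\tilde k)\,d\tilde k=\pm1,
$$
and $\Index(D_{\Phi_*})=\pm4$.
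\end{proof}

Fix such a $v$, write $P=P_{1,v}$ and $\Phi=\Phi_{1,v}$, and let $\psi$
be a unit vector in the kernel of $D_\Phi$. Define a probability measure
on $G$ by
$$
\mu(g)=\int_Y\chi_g|\psi|^2 .
$$

\begin{lemma}\label{hypotheses}
The pair $(v,\mu)$ satisfies the hypotheses of Theorem~\ref{centres}.
\end{lemma}

\begin{proof}
Let $\phi$ be supported in $yB_N$, and put $\xi=\tilde\phi\psi$. We
claim that $\|D_\Phi\xi\|\ge\frac12\lambda\|\xi\|$. If
$\|\Phi\|\ge\lambda$ on the support of $\xi$, this follows from
\eqref{square}. If not, then \eqref{window} holds for some $g\in yB_N$.
By the choice of $B$, every element of $yB_{N'}$ then satisfies the
conditions of Proposition~\ref{monopole}(c). So
$\|D\xi\|\ge\frac34\lambda\|\xi\|$ by Lemma~\ref{localgap}, and the
claim again follows from \eqref{square}.

Since $D_\Phi\psi=0$, we have $|D_\Phi\xi|=|d\tilde\phi|\,|\psi|$
pointwise. Using \eqref{interp} twice,
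$$
\sum_g\phi(g)^2\mu(g)\le2\|\xi\|^2+2\sum_g|\nabla\phi|^2(g)\mu(g)
\le A\sum_g|\nabla\phi|^2(g)\mu(g).
$$
This is hypothesis (a).

Taking $\Psi=\Phi$ in \eqref{virial} gives
$\int_Y\|\widetilde P\|^2|\psi|^2\le m^2/8$, and so by \eqref{interp},
$$
\sum_g\|P(g)\|^2\mu(g)\le m^2/4+32=r^2 .
$$
For each $g$, either $f_V(g)=f(g)$ or $\rho(g)=N$. In both cases
$\min(\|f(g)-v\|,N)\le\|P(g)\|$. This gives hypothesis (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{actual}.]
Take $\Psi=(\tilde q_v,0,0)$ in \eqref{virial}. By Lemma~\ref{sign}(a)
we obtain
$$
t\int_Y\tilde q_v^{\,2}\,|\psi|^2\le\int_Y|d\tilde q_v|\,|\psi|^2 .
$$
By Lemma~\ref{hypotheses} and Theorem~\ref{centres}, the stable elements
have $\mu$-measure at least $1-\varepsilon$. Insert the partition of
unity $\sum\chi_g$ in both integrals and use Lemma~\ref{sign}(b). The
left side is at least $t(1-\varepsilon)$. Since
$|d\tilde q_v|\le2C_0$, the right side is at most $2C_0\varepsilon$.
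This contradicts the choice of $\varepsilon$ in
Notation~\ref{constants}, and so proves Theorems~\ref{actual}
and~\ref{main1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}.]
Suppose that $M$ has dimension $n\le4$ and vanishing $\ell^2$-homology.
Then the Laplacian on forms on $\widetilde M$ is bounded below by a
positive constant, and the same is true on
$\widetilde M\times\R^{4-n}$. This contradicts Theorem~\ref{main1}.

For $n\ge6$ the manifold is provided by Theorem~\ref{hrs}. For $n=5$,
let $K$ be the $3$-complex in that theorem. Thicken its $2$-skeleton to
a parallelizable $6$-dimensional handlebody with handles of index at
most two. The inclusion of the boundary is $3$-connected, so the
attaching maps of the $3$-cells are represented by disjoint embedded
$2$-spheres in the $5$-dimensional boundary. Their normal bundles have
rank three and are stably trivial, hence trivial. Attaching $3$-handles
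gives a compact oriented $6$-manifold $W$ homotopy equivalent to $K$.
Since $W$ is built from $M=\partial W$ with handles of index at least
three, $\pi_1(M)=G$. The groups $H_*(W,\ell^2(G))$ vanish, and by
Poincar\'e duality so do the groups $H_*(W,M,\ell^2(G))$. The exact
sequence of the pair gives $H_*(M,\ell^2(G))=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} U.~Bader and R.~Sauer, \emph{Uniform waist inequalities in
codimension two for manifolds with Kazhdan fundamental group},
arXiv:2407.19783.

\bibitem{Bunke} U.~Bunke, \emph{A $K$-theoretic relative index theorem
and Callias-type Dirac operators}, Math. Ann. \textbf{303} (1995),
241--279.

\bibitem{Eldan} R.~Eldan, \emph{Thin shell implies spectral gap up to
polylog via a stochastic localization scheme}, Geom. Funct. Anal.
\textbf{23} (2013), 532--569.

\bibitem{FW} M.~Farber and S.~Weinberger, \emph{On the
zero-in-the-spectrum conjecture}, Ann. of Math. \textbf{154} (2001),
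139--154.

\bibitem{Gersten} S.~M. Gersten, \emph{Subgroups of word hyperbolic
groups in dimension 2}, J. London Math. Soc. \textbf{54} (1996),
261--283.

\bibitem{GKS} V.~M. Gol'dshtein, V.~I. Kuz'minov and I.~A. Shvedov,
\emph{De Rham isomorphism of the $L_p$-cohomology of noncompact
Riemannian manifolds}, Siberian Math. J. \textbf{29} (1988), 190--197.

\bibitem{Gromov86} M.~Gromov, \emph{Large Riemannian manifolds}, in
Curvature and Topology of Riemannian Manifolds, Lecture Notes in Math.
1201, Springer, 1986, 108--121.

\bibitem{Gromov93} M.~Gromov, \emph{Asymptotic invariants of infinite
groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge University
Press, 1993.

\bibitem{GM} D.~Groves and J.~F. Manning, \emph{Dehn filling in
relatively hyperbolic groups}, Israel J. Math. \textbf{168} (2008),
317--429.

\bibitem{GH} E.~Guentner and N.~Higson, \emph{A note on Toeplitz
operators}, Internat. J. Math. \textbf{7} (1996), 501--513.

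\bibitem{HK} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory
for groups which act properly and isometrically on Hilbert space},
Invent. Math. \textbf{144} (2001), 23--74.

\bibitem{HRS} N.~Higson, J.~Roe and T.~Schick, \emph{Spaces with
vanishing $\ell^2$-homology and their fundamental groups (after Farber
and Weinberger)}, Geom. Dedicata \textbf{87} (2001), 335--343.

\bibitem{Illman} S.~Illman, \emph{Existence and uniqueness of
equivariant triangulations of smooth proper $G$-manifolds with some
applications to equivariant Whitehead torsion}, J. Reine Angew. Math.
\textbf{524} (2000), 129--183.

\bibitem{KN} D.~Kielak and P.~W. Nowak, \emph{Coboundary expansion and
Gromov hyperbolicity}, arXiv:2309.06215.

\bibitem{KKL} D.~Kirstein, C.~Kremer and W.~L\"uck, \emph{Some problems
and conjectures about $L^2$-invariants}, arXiv:2311.17830.

\bibitem{Lott} J.~Lott, \emph{The zero-in-the-spectrum question},
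Enseign. Math. \textbf{42} (1996), 341--376.

\bibitem{Lueck} W.~L\"uck, \emph{$L^2$-Invariants: Theory and
Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem{OpenAI} OpenAI, \emph{A torsion-free counterexample to reduced
Baum--Connes injectivity}, preprint, 2026, github.com/openai/math.

\bibitem{PT} J.~Peterson and A.~Thom, \emph{Group cocycles and the ring
of affiliated operators}, Invent. Math. \textbf{185} (2011), 561--592.

\bibitem{Roe} J.~Roe, \emph{Hyperbolic groups have finite asymptotic
dimension}, Proc. Amer. Math. Soc. \textbf{133} (2005), 2489--2490.

\bibitem{Shalom} Y.~Shalom, \emph{Rigidity of commensurators and
irreducible lattices}, Invent. Math. \textbf{141} (2000), 1--54.

\bibitem{Yu98} G.~Yu, \emph{The Novikov conjecture for groups with
finite asymptotic dimension}, Ann. of Math. \textbf{147} (1998),
325--355.

\bibitem{Yu00} G.~Yu, \emph{The coarse Baum--Connes conjecture for
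spaces which admit a uniform embedding into Hilbert space}, Invent.
Math. \textbf{139} (2000), 201--240.

\end{thebibliography}

\end{document}
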